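\documentclass[leqno,12pt]{article}
\usepackage{amssymb,amsmath}
\title{Exponential sums over polytopes in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newenvironment{proof}{\noindent{\bf Proof. }}{$\Box$\par\medskip}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\q}{{\mathfrak q}}
\newcommand{\s}{{\mathfrak s}}
\newcommand{\cc}{{\mathfrak c}}
\newcommand{\dd}{{\mathfrak d}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\sgn}{\operatorname{sgn}}
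\begin{document}
\maketitle

\section{Introduction}

Many questions about the integral points of a rational convex polytope
$\p\subset\R^d$ come down to evaluating a sum
\begin{equation}\label{sum}
\sum_{x\in\p\cap\Z^d}h(x)\,e^{-F(x)+2i\pi G(x)},
\end{equation}
where $h$, $F$, $G$ are polynomials with rational coefficients. For
$F=0$, this is a Weyl sum. For $G=0$ and $h=1$, it is a partition
function, whose largest term solves the integer program $\min F$. Let
the dimension $d$ be fixed. The number of terms is exponential in the
size of the data, and one asks whether $n$ binary digits of the sum can
be found in time polynomial in this size and in $n$.

The case $F=G=0$ is well understood. Barvinok \cite{bar} treated $h=1$,
and De Loera, Hemmecke, K\"oppe and Weismantel \cite{dhkw} treated any
polynomial $h$. The local Euler-Maclaurin formula of Berline and Vergne
\cite{bv} distributes the sum over the faces of $\p$ in a computable
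way. These methods rest on the summation of geometric series, which
confines them to exponents of degree one.

In higher degree, three particular cases have been studied. Hiary
\cite{hiary} computes (\ref{sum}) in polynomial time when $d=1$, $F=0$
and $G$ is quadratic; this result underlies his fast evaluation of the
Riemann zeta function. When the sum runs over the whole lattice, with
$F$ positive definite and $G$ quadratic, it is a Riemann theta function,
which is computed by Siegel reduction \cite{theta}. Finally, the minimum
of $F$ can be found in polynomial time if $F$ is convex \cite{kp}, or if
$d=2$ and $F$ is quadratic \cite{dw} or cubic \cite{dhwz}. The last two
papers leave the case $d\geq3$ open.

\medskip
We determine here the degrees for which the problem is tractable.
\emph{In every fixed dimension, the sum (\ref{sum}) can be computed in
polynomial time provided that}
\begin{equation}\label{degrees}
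\deg F\leq3\qquad\mbox{and}\qquad\deg G\leq2 .
\end{equation}
There is no convexity assumption on $F$ and no diophantine assumption on
$G$, and the degree of $h$ is part of the input. Since the sum may be
doubly exponentially large or small, it is returned in floating form:
the algorithm gives the exact minimum $m$ of $F$ on $\p\cap\Z^d$, and
the product of (\ref{sum}) by $e^m$ within $2^{-n}$ (Theorem
\ref{main}). For $d\geq2$, neither bound in (\ref{degrees}) can be
raised unless ${\rm P}={\rm NP}$ (Proposition \ref{hard}).

In particular, Hiary's theorem holds for polytopes of any fixed
dimension (Theorem \ref{phase}), and integer cubic programming over
polytopes is polynomial in any fixed dimension (Theorem \ref{minimum}).
We can also count exactly the optimal and nearly optimal solutions of
such a program, and sample from the distribution proportional to
$e^{-F}$ (Corollaries \ref{levels} and \ref{sample}).

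\medskip
The two factors of the weight call for different methods. For the
oscillating factor, we replace the indicator function of a simplex by a
short combination of Gaussians, with an exponentially small error at
integral points. The sum becomes a short combination of theta functions.
No unimodular decomposition is used. (For plain counting, a different
way to avoid it is given in \cite{xz}.)

This method fails for $e^{-F}$, because this function can be doubly
exponentially larger, just outside $\p$ or between lattice points, than
any term of the sum. Our main construction is a description of the
integral points where $F\leq m+T$, for arbitrary $T\geq0$. Once they are
sorted by parity, they lie in polynomially many \textbf{convex}
polytopes on which
$$
|F-m|\leq352(d+1)^3\,T
$$
(Theorem \ref{cover}). The reason is that a cubic which is small at the
vertices of a simplex, and non negative at a few lattice points inside
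and around it, is small on the whole simplex. On these polytopes
$e^{-F}$ can be replaced by a polynomial of low degree. When $G=0$, this
brings us back to the sums computed in \cite{bv}.

\medskip
Several of our tools are borrowed. Proposition \ref{theta} is Siegel's
reduction, with the bit complexity made explicit. Lemma \ref{sign} is a
standard quadrature \cite{bm}. Lemma \ref{frame} is the barycentric
spanner of \cite{ak}. Minimization by cuts at integral points appears in
\cite{bo} and \cite{vgzc}, and the cells of Lemma \ref{cells} are a
variant of the reflecting sets of \cite{chkm}. The idea of combining
such cells and cuts to minimize an indefinite quadratic form is one that
we recall from a recent announcement of Ari and Hildebrand. We have not
been able to check this recollection or the scope of their work. We
therefore claim no priority for the quadratic case of Theorem
\ref{minimum}, and the cubic case is subject to the same reservation. To
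our knowledge, Theorems \ref{phase}, \ref{cover} and \ref{main} are new.

\section{Definitions and notations}

The dimension $d$ is fixed throughout. Constants, and the degrees of
polynomial bounds, may depend on it. A polytope is a bounded subset of
$\R^d$ given by finitely many rational linear inequalities; it need not
have dimension $d$. A polynomial is given by the list of all its
coefficients, so its degree is at most its size. The letter $n$ denotes
the required number of binary digits. \emph{Polynomial time} means time
polynomial in $n$ and in the binary size of the data. We call a positive
quantity \emph{moderate} if its logarithm is bounded above by such a
polynomial.

A \emph{class modulo} $M$ is a set $x_0+M\Z^d$ with $x_0\in\Z^d$. The
substitution $x=x_0+My$ turns a problem about a class into the same
problem about $\Z^d$, without changing degrees. On integral points, a
strict rational inequality is equivalent to a weak one, obtained by
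clearing denominators.

The \emph{normalized volume} of a $k$-dimensional polytope with integral
vertices is $k!$ times its volume with respect to the lattice of its
affine span. It is a positive integer, and it is moderate if the
vertices have moderate norm.

We use three classical algorithms, each of which runs in polynomial
time.

\smallskip
\noindent$\bullet$ One can list the faces of an arrangement of rational
hyperplanes, and one can partition a polytope into relatively open
rational simplices.

\noindent$\bullet$ One can find an integral point in a polytope, or
decide that there is none \cite{lenstra}.

\noindent$\bullet$ Given a positive definite rational matrix $Y$, one
can find $U\in{\rm GL}(d,\Z)$ such that $^tUYU$ is reduced in the sense
of \cite{lll}. For a constant $c_d$, every reduced matrix $Y$ satisfies
\begin{equation}\label{reduced}
\prod_jY_{jj}\leq c_d\det Y,\qquad
\la Yv,v\ra\geq c_d^{-1}Y_{11}|v|^2\quad(v\in\R^d).
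\end{equation}

\section{Sums with a quadratic phase}

We begin with sums over the whole lattice.

\begin{proposition}\label{theta}
Let $q(x)=\la Ax,x\ra+2\la b,x\ra+c$ have coefficients in $\Q(i)$, with
$A$ symmetric. Assume that $Y=\re A$ is positive definite and that
$\re q\geq0$ on $\R^d$. For $h\in\Q[x]$, the sum
$\sum_{x\in\Z^d}h(x)e^{-\pi q(x)}$ can be computed within $2^{-n}$ in
polynomial time.
\end{proposition}

\begin{proof}
Assume first that $h=1$. We keep the sum in the form
$\gamma\sum_xe^{-\pi q(x)}$, starting with $\gamma=1$, and we alternate
two operations.

\smallskip
(R) Make a unimodular change of variables so that $Y$ is reduced. Let
$B$ be an integral symmetric matrix nearest to $\im A$, and subtract
$i(\la Bx,x\ra+\sum_jB_{jj}x_j)$ from $q$. The expression in parentheses
is even on $\Z^d$, so the sum does not change. Now $|\im A_{jk}|\leq1/2$
for all $j,k$. If $Y_{11}\geq1/2$, stop.

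(P) Otherwise $a=A_{11}$ satisfies $|a|^2<1/2$. Write $x=(x_1,x')$ and
$q=ax_1^2+2x_1u(x')+r(x')$. Poisson summation in $x_1$ replaces $\gamma$
by $a^{-1/2}\gamma$ and $q$ by
$$
q'(x)=r(x')-\frac{(u(x')+ix_1)^2}{a}.
$$
On matrices, this is the transformation
$$
A=\begin{pmatrix}a&{}^tw\\ w&A''\end{pmatrix}\ \longmapsto\
A'=\begin{pmatrix}1/a&-i\,{}^tw/a\\ -iw/a&A''-w\,{}^tw/a\end{pmatrix}.
$$

Both operations preserve the norm of $\gamma e^{-\pi q}$ in $L^2(\R^d)$,
the second by Plancherel's theorem. Hence $Y'=\re A'$ is positive
definite. The same theorem, applied with $b=c=0$, gives
\begin{equation}\label{det}
\det Y'=|a|^{-2}\det Y.
\end{equation}

We now bound the number of steps. The maximal minors of the $d\times2d$
matrix $(I\,|\,A)$ generate a fractional ideal of $\Z[i]$. It contains
$1$, so it equals $\delta^{-1}\Z[i]$ for a nonzero Gaussian integer
$\delta$. Operation (R) multiplies $(I\,|\,A)$ on both sides by matrices
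invertible over $\Z[i]$, and preserves this ideal. As for (P), multiply
$(I\,|\,A)$ on the left by
$$
\begin{pmatrix}-i/a&0\\ -w/a&I\end{pmatrix},
$$
exchange the columns $1$ and $d+1$, and multiply these two columns by
$i$. The result is $(I\,|\,A')$. Thus (P) multiplies $|\delta|$ by
$|a|$. If the index $0$ denotes initial values, then $|\delta_0|$ is
moderate and (P) is performed at most $\log_2|\delta_0|^2$ times.

Next we bound the sizes. At every stage $\delta A$ has entries in
$\Z[i]$ and $|\delta|\leq|\delta_0|$. Hence
$Y_{jj}\geq|\delta_0|^{-2}$, while $\det Y\leq|\delta_0|^2\det Y_0$ by
(\ref{det}). By (\ref{reduced}), the size of $A$ after each operation
(R) is therefore bounded by a fixed polynomial in the size of the data.
The same then holds for $A'$ and for the next change of variables. Each
operation applies to $b$ an affine map whose size is bounded in this
way, and (P) subtracts $b_1^2/a$ from $c$. So $b$ and $c$ also keep
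polynomial size.

When the process stops, we have
$$
|\gamma e^{-\pi q(x)}|=Me^{-\pi\la Y(x-x_*),x-x_*\ra},\qquad
x_*=-Y^{-1}\re b.
$$
Initially $M\leq1$. By the invariance of the $L^2$ norm,
$M\leq(\det Y/\det Y_0)^{1/4}\leq|\delta_0|^{1/2}$. Since
$Y_{11}\geq1/2$, (\ref{reduced}) shows that it suffices to sum over the
points with $|x-x_*|^2=O(n+\log|\delta_0|)$. There are polynomially many
of them. As $1\leq|\gamma|\leq|\delta_0|^{1/2}$, both $|\gamma|$ and
$|e^{-\pi q(x)}|$ are moderate, and each term can be evaluated to the
required absolute precision in polynomial time.

\smallskip
For a general $h$, let $\tilde h$ be obtained from $h$ by substituting
$\sin(2\pi\eta x_j)/(2\pi\eta)$ for each $x_j$, with $\eta>0$ rational.
Then
$$
|h(x)-\tilde h(x)|\leq C\eta^2(1+|x|)^{\deg h+2},
$$
with $C$ moderate. The sum of $(1+|x|)^{\deg h+2}|e^{-\pi q(x)}|$ over
$\Z^d$ is moderate, because $\|Y^{-1}\|$ and $|Y^{-1}\re b|$ are. So we
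may replace $h$ by $\tilde h$, with $1/\eta$ moderate. Now $\tilde h$ is
a combination, with explicit coefficients of moderate modulus, of at
most $(2\deg h+1)^d$ characters $e^{2i\pi\eta\la k,x\ra}$. Each of them
can be absorbed into $q$ without changing $\re q$.
\end{proof}

To pass to polytopes, we write the sign function in terms of Gaussians.

\begin{lemma}\label{sign}
Let $n\geq1$ and $R\geq2$ be integers and let $\rho=1+1/n$. For a
suitable $K=O(n(n+\log R))$, the function
$$
\sigma(t)=2(\log\rho)\,t\sum_{|k|\leq K}\rho^ke^{-\pi\rho^{2k}t^2}
$$
satisfies $|\sigma|\leq2$ on $\R$, and $|\sigma(t)-\sgn t|\leq2^{-n}$
for $1\leq|t|\leq R$.
\end{lemma}

\begin{proof}
As $\sigma$ is odd, we may take $t=e^u$. Put $\tau=\log\rho\leq1/n$ and
$\phi(u)=2e^ue^{-\pi e^{2u}}$, so that
$\sigma(t)=\tau\sum_{|k|\leq K}\phi(u+k\tau)$. We have
$$
\int_\R\phi(u)e^{iyu}du=\pi^{-\frac{1+iy}2}\,
\Gamma\Big(\frac{1+iy}2\Big).
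$$
This equals $1$ at $y=0$, and its modulus is
$\cosh(\pi y/2)^{-1/2}\leq\sqrt2e^{-\pi|y|/4}$. By Poisson summation,
$$
\Big|\tau\sum_{k\in\Z}\phi(u+k\tau)-1\Big|
\leq2\sqrt2\sum_{j\geq1}e^{-\pi^2jn/2}\leq2^{-n-1}.
$$
All terms are positive, so $0\leq\sigma(t)\leq2$. Moreover
$\phi(v)\leq\min(2e^v,e^{-v})$. Hence, for $0\leq u\leq\log R$, the
terms with $|k|>K$ contribute at most $(2R+1)\rho^{-K}$. Choose $K$ so
that this is at most $2^{-n-1}$.
\end{proof}

\begin{theorem}\label{phase}
Let $\p$ be a polytope and let $h,G\in\Q[x]$ with $\deg G\leq2$. The sum
$\sum_{x\in\p\cap\Z^d}h(x)e^{2i\pi G(x)}$ can be computed within
$2^{-n}$ in polynomial time.
\end{theorem}

\begin{proof}
It is enough to treat a relatively open simplex $\s$. If $\lambda$ is an
affine function with integral coefficients, then on $\Z^d$ the condition
$\lambda>0$ means $2\lambda-1>0$, and the condition $\lambda=0$ means
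$1\pm2\lambda>0$. Thus $\s\cap\Z^d$ is defined in $\Z^d$ by at most
$2d+1$ inequalities $\ell_j>0$, where each $\ell_j$ takes odd values on
$\Z^d$.

Let $\epsilon>0$, with $1/\epsilon$ moderate. First choose a rational
$\eta>0$, with $1/\eta$ moderate, such that inserting the factor
$e^{-\pi\eta|x|^2}$ changes the sum over $\s\cap\Z^d$ by at most
$\epsilon$. The series $\sum_{x\in\Z^d}|h(x)|e^{-\pi\eta|x|^2}$ has a
moderate upper bound $H$, and its terms outside some ball of moderate
radius add up to at most $\epsilon$. Let $R$ be a moderate bound for all
the $|\ell_j|$ on this ball. Take $\sigma$ as in Lemma \ref{sign}, with
error at most $\epsilon/H$, and put
$$
\psi(x)=\prod_j\frac{1+\sigma(\ell_j(x))}2.
$$
The difference between $\psi$ and the indicator function of $\s$ is
$O(\epsilon/H)$ at the integral points of the ball, and $O(1)$
elsewhere. So the required sum equals
$$
\sum_{x\in\Z^d}h(x)\psi(x)e^{-\pi\eta|x|^2+2i\pi G(x)}+O(\epsilon).
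$$
Expand the product $\psi$. As the number of factors is bounded, we
obtain polynomially many series. Each is a power of $\log\rho$ times a
series to which Proposition \ref{theta} applies, with
$$
q(x)=\eta|x|^2+\sum_{j\in J}\rho^{2k_j}\ell_j(x)^2-2iG(x)
$$
for some set of indices $J$.
\end{proof}

\section{The minimum of a cubic polynomial}

The sets of integral points which we consider are too large to be
listed. We locate them by means of a few of their elements.

\begin{definition}
A frame of a finite set $S\subset\Z^d$ is an affinely independent family
$x_0,\dots,x_k$ in $S$ such that $S$ is contained in the polytope
$$
\Omega(x_0,\dots,x_k)=\Big\{\sum_i\lambda_ix_i\;;\
\sum_i\lambda_i=1,\ |\lambda_i|\leq2\Big\}.
$$
\end{definition}

\begin{lemma}\label{frame}
Let $S$ be a set of integral points of a given polytope. Assume that,
for any rational affine function $\lambda$, we can find in polynomial
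time a point of $S$ where $\lambda>0$, or decide that there is none.
Then we can find in polynomial time a frame of $S$, or decide that $S$
is empty.
\end{lemma}

\begin{proof}
The function $\lambda=1$ gives a first point. Taking for $\pm\lambda$
the equations of the affine span of the points already found, we obtain
an affine basis $x_0,\dots,x_k\in S$ of the span of $S$. Let $\lambda_i$
be the barycentric coordinates. As long as some $x\in S$ satisfies
$|\lambda_i(x)|>2$, replace $x_i$ by $x$. Each replacement at least
doubles the normalized volume of the simplex, so there are polynomially
many of them.
\end{proof}

By a \emph{cut at} $x$, we mean a set $H_x$ which is defined by one
rational affine inequality, strict or not, and which does not contain
$x$. It may be empty.

\begin{lemma}\label{cuts}
Let $\cc$ be a polytope. Assume that a polynomial time procedure
associates a cut $H_x$ to every $x\in\cc\cap\Z^d$. Then we can find in
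polynomial time a set $X\subset\cc\cap\Z^d$ such that
$\cc\cap\bigcap_{x\in X}H_x$ has no integral point.
\end{lemma}

\begin{proof}
We eliminate the classes modulo $(d+1)!$ one after the other. Let $S$ be
the set of points of the current class which lie in $\cc$ and in all the
cuts made so far. If $S$ is not empty, Lenstra's algorithm and Lemma
\ref{frame} give a frame $x_0,\dots,x_k$. Its barycenter $x$ lies in
$\cc$, and it is integral because the $x_i$ are congruent modulo $k+1$.
We add $x$ to $X$ and repeat.

If $k=0$, this step empties $S$. Otherwise let $K$ be the convex hull of
$S$, and let
$$
B=\Big\{\sum_i\lambda_ix_i\;;\ \sum_i\lambda_i=1,\
0\leq\lambda_i\leq\frac2{k+1}\Big\}.
$$
Then $B\subset K\subset\Omega(x_0,\dots,x_k)$, and the ratio
$\vol B/\vol\Omega$ is a positive number which depends only on $k$. The
set $B$ is symmetric about $x$, and $H_x$ is convex and does not contain
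$x$. So $H_x$ misses at least half of $B$. Therefore each step lowers
the dimension of $K$, or multiplies its normalized volume by a factor
bounded by a constant smaller than $1$. The number of steps is
polynomial. All the cuts have polynomial size, since they are computed
from integral points of $\cc$.
\end{proof}

\begin{lemma}\label{negative}
Let $Q$ be a rational quadratic form, and let $\dd$ be a polytope of the
form $\{v\;;\ |\alpha_j(v)|\leq w_j\mbox{ for all }j\}$, with linear
$\alpha_j$. We can find in polynomial time a vector $v\in\dd\cap\Z^d$
with $Q(v)<0$, or decide that there is none.
\end{lemma}

\begin{proof}
For some integer $s$ of polynomial magnitude, $0$ is the only integral
point of $2^{-s}\dd$. We start with $t=2^{-s}$ and double $t$, until a
negative value is found or $t=1$. So assume that $Q\geq0$ on
$t\dd\cap\Z^d$. We have to minimize $Q$ on $2t\dd\cap\Z^d$.

The hyperplanes $\alpha_j=rtw_j$, for $r\in\{0,\pm1,\pm2\}$, divide
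$2t\dd$ into polynomially many faces. Their closures $\cc$ satisfy
$\cc-\cc\subset t\dd$. Apply Lemma \ref{cuts} to each $\cc$, with
$$
H_x=\{y\;;\ \la\nabla Q(x),y-x\ra<0\}.
$$
Every $y\in\cc\cap\Z^d$ lies outside $H_x$ for some $x\in X$, and then
$$
Q(y)=Q(x)+\la\nabla Q(x),y-x\ra+Q(y-x)\geq Q(x).
$$
Thus the minimum of $Q$ on $\cc\cap\Z^d$ is attained on $X$.
\end{proof}

We now divide $\p$ into cells which are small compared with their
distance to each facet.

\begin{lemma}\label{cells}
Given a nonempty polytope $\p$, we can construct in polynomial time
pairwise disjoint polytopes $\cc$ which cover $\p\cap\Z^d$, and for each
of them a polytope $\dd$ as in Lemma \ref{negative}, such that
\begin{equation}\label{room}
\cc-\cc\subset\dd,\qquad\cc+2\dd\subset\p.
\end{equation}
\end{lemma}

\begin{proof}
Write $\p=\{x\;;\ \ell_j(x)\geq0\}$, where $\ell_j$ has integral
coefficients and linear part $\alpha_j$. Partition the non negative
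integers into consecutive intervals $[a,b]$ with $b=\lfloor3a/2\rfloor$.
Polynomially many of them cover the values of the $\ell_j$ on
$\p\cap\Z^d$. To a choice of one interval $[a_j,b_j]$ for each $j$,
associate
$$
\cc=\{x\;;\ a_j\leq\ell_j(x)\leq b_j\},\qquad
\dd=\{v\;;\ |\alpha_j(v)|\leq b_j-a_j\}.
$$
Then (\ref{room}) holds, because $2(b_j-a_j)\leq a_j$. The choices for
which $\cc$ contains an integral point correspond to distinct chambers
of the arrangement of all the hyperplanes $\ell_j=a-\frac12$ and
$\ell_j=b+\frac12$. We list these chambers and keep the corresponding
choices.
\end{proof}

\begin{theorem}\label{minimum}
Let $\p$ be a polytope and let $F\in\Q[x]$ have degree at most $3$. We
can find in polynomial time a point where $F$ attains its minimum on
$\p\cap\Z^d$, or decide that this set is empty.
\end{theorem}

\begin{proof}
Let $Q_x(v)=\partial_v^2F(x)$. This is a quadratic form in $v$ and an
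\emph{affine} function of $x$, and
\begin{equation}\label{second}
F(x+v)+F(x-v)-2F(x)=Q_x(v).
\end{equation}
Fix a pair $(\cc,\dd)$ given by Lemma \ref{cells}. For
$x\in\cc\cap\Z^d$, apply Lemma \ref{negative} to $Q_x$ and $\dd$, and
define a cut as follows.

\smallskip
(a) If $v\in\dd\cap\Z^d$ is found with $Q_x(v)<0$, let
$H_x=\{y\;;\ Q_y(v)\geq0\}$.

(b) Otherwise, let $H_x=\{y\;;\ \la\nabla F(x),y-x\ra<0\}$.

\smallskip
\noindent Let $X$ be the set given by Lemma \ref{cuts}. We claim that if
$\cc$ contains a point $y$ which minimizes $F$ on $\p\cap\Z^d$, then $X$
contains such a point too.

By (\ref{room}) and (\ref{second}), $Q_y\geq0$ on $\dd\cap\Z^d$. So $y$
lies in every cut of type (a), and it must lie outside a cut $H_x$ of
type (b), with $x\in X$. Put $\varphi(s)=F(x+s(y-x))$. As
$y-x\in\dd\cap\Z^d$, we have
$$
\varphi'(0)\geq0,\qquad\varphi''(0)=Q_x(y-x)\geq0,\qquad
\varphi''(1)=Q_y(y-x)\geq0.
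$$
Since $\varphi''$ is affine, $\varphi$ is convex on $[0,1]$. Hence
$F(y)\geq F(x)$, which proves the claim. It remains to compare the
values of $F$ on the sets $X$ of all the cells.
\end{proof}

\section{The main construction}

In this section, $\p$ contains an integral point, $F\in\Q[x]$ has degree
at most $3$, and $m$ is its minimum on $\p\cap\Z^d$. We put
$C=352(d+1)^3$.

\begin{lemma}\label{small}
Let $T\geq0$ and let $\cc$ be a cell of Lemma \ref{cells}. Let
$x_0,\dots,x_k$, with $k\leq d$, be integral points of $\cc$ which are
congruent modulo $2$ and satisfy $F(x_i)\leq m+T$. Then
$$
|F-m|\leq CT\quad\mbox{on }\ \Omega(x_0,\dots,x_k).
$$
\end{lemma}

\begin{proof}
On the hyperplane $\sum_i\lambda_i=1$, the function
$F(\sum_i\lambda_ix_i)-m$ coincides with a homogeneous cubic
$$
\Phi(\lambda)=\sum_ia_i\lambda_i^3+\sum_{i\neq j}b_{ij}\lambda_i^2\lambda_j
+\sum_{i<j<l}c_{ijl}\lambda_i\lambda_j\lambda_l.
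$$
We know that $\Phi(\lambda)\geq0$ whenever $\sum_i\lambda_ix_i$ is an
integral point of $\p$, and that $0\leq a_i\leq T$. We bound the other
coefficients by testing five kinds of points.

By (\ref{room}) and the congruence, $2x_i-x_j$, $2x_j-x_i$ and
$(x_i+x_j)/2$ are integral points of $\p$. At the first one,
$\Phi=8a_i-a_j-4b_{ij}+2b_{ji}$, and at the last one,
$8\Phi=a_i+a_j+b_{ij}+b_{ji}$. We obtain
$$
2b_{ij}-b_{ji}\leq4T,\qquad2b_{ji}-b_{ij}\leq4T,\qquad
b_{ij}+b_{ji}\geq-2T.
$$
The first two inequalities give $b_{ij}\leq4T$, and the last two give
$3b_{ij}\geq-8T$. Thus $|b_{ij}|\leq4T$.

By (\ref{room}) again, $x_i+x_j-x_l$ and $3x_i-x_j-x_l$ are integral
points of $\p$. The product $\lambda_i\lambda_j\lambda_l$ equals $-1$ at
the first and $3$ at the second. With the bounds already obtained, this
gives
$$
c_{ijl}\leq2T+6\cdot4T,\qquad-3c_{ijl}\leq27T+26\cdot4T.
$$
So every coefficient of $\Phi$ is at most $44T$ in absolute value. For
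$|\lambda_i|\leq2$, it follows that
$|\Phi(\lambda)|\leq44T(\sum_i|\lambda_i|)^3\leq CT$.
\end{proof}

\begin{theorem}\label{cover}
Given $\p$, $F$ and a rational number $T\geq0$, we can construct in
polynomial time a family of polytopes $\q_\alpha\subset\p$ and of
classes $\kappa_\alpha$ modulo $2$ with the following properties.

(a) The sets $\q_\alpha\cap\kappa_\alpha$ are pairwise disjoint.

(b) Their union contains every $x\in\p\cap\Z^d$ with $F(x)\leq m+T$.

(c) On each $\q_\alpha$, we have $|F-m|\leq CT$.
\end{theorem}

\begin{proof}
Compute $m$ by Theorem \ref{minimum}. For each cell $\cc$ of Lemma
\ref{cells} and each class $\kappa$ modulo $2$, consider
$$
S=\{x\in\cc\cap\kappa\;;\ F(x)\leq m+T\}.
$$
To look for a point of $S$ where $\lambda>0$, we minimize $F$ on
$\cc\cap\kappa\cap\{\lambda>0\}$, again by Theorem \ref{minimum}. Thus
Lemma \ref{frame} applies. If $S$ is not empty, it gives a frame
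$x_0,\dots,x_k$, and we add to the family the polytope
$\cc\cap\Omega(x_0,\dots,x_k)$ with the class $\kappa$. Property (a)
holds because the cells are disjoint, (b) follows from the definition of
a frame, and (c) is Lemma \ref{small}.
\end{proof}

For $T=0$, the union in (b) is exactly the set of optimal solutions. By
\cite{bar}, the generating function of this set is therefore a short sum
of rational functions, computable in polynomial time.

\section{The summation theorem}

\begin{theorem}\label{main}
Fix $d$. There is an algorithm which takes a polytope $\p\subset\R^d$
containing an integral point, an integer $n\geq1$, and polynomials
$h,F,G\in\Q[x]$ with $\deg F\leq3$ and $\deg G\leq2$, and which returns
$m=\min_{\p\cap\Z^d}F$ and a number $z\in\Q(i)$ such that
$$
\Big|z-e^m\sum_{x\in\p\cap\Z^d}h(x)e^{-F(x)+2i\pi G(x)}\Big|\leq2^{-n}.
$$
Its running time is polynomial in $n$ and in the size of $\p,h,F,G$.
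\end{theorem}

\begin{proof}
Let $H\geq1$ be a moderate upper bound for
$\sum_{x\in\p\cap\Z^d}|h(x)|$. Apply Theorem \ref{cover} with
$T=n+2+\lceil\log_2H\rceil$. By (b), the points outside the sets
$\q_\alpha\cap\kappa_\alpha$ contribute at most $e^{-T}H\leq2^{-n-2}$ to
the normalized sum.

Let $E(u)$ be the Taylor polynomial of $e^{-u}$ of degree $r=6CT$. For
$0\leq u\leq CT$, we have
$$
|e^{-u}-E(u)|\leq\frac{(CT)^{r+1}}{(r+1)!}
\leq\Big(\frac{eCT}{r+1}\Big)^{r+1}\leq2^{-T}.
$$
By (a) and (c), the normalized sum is therefore within $2^{-n-1}$ of
\begin{equation}\label{final}
\sum_\alpha\ \sum_{x\in\q_\alpha\cap\kappa_\alpha}
h(x)\,E(F(x)-m)\,e^{2i\pi G(x)}.
\end{equation}
Since $d$ is fixed and $r$ is polynomially bounded, the polynomial
$h\,E(F-m)$ can be expanded in polynomial time. There are polynomially
many indices $\alpha$, so Theorem \ref{phase} gives (\ref{final}) within
$2^{-n-1}$ in polynomial time.
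\end{proof}

When $G=0$, the inner sums in (\ref{final}) can also be evaluated
exactly, as in \cite{dhkw} or \cite{bv}. Another choice of the
polynomial $E$ leads to exact counts.

\begin{corollary}\label{levels}
Assume that $F$ has integral coefficients. For an integer $T\geq0$, the
numbers
$$
N_j={\rm Card}\,\{x\in\p\cap\Z^d\;;\ F(x)=m+j\},\qquad0\leq j\leq T,
$$
can be computed exactly, in time polynomial in $T$ and in the size of
$\p$ and $F$.
\end{corollary}

\begin{proof}
On the sets $\q_\alpha\cap\kappa_\alpha$, the function $F-m$ takes its
values in $\{0,1,\dots,CT\}$. Let $E$ be the interpolation polynomial
which equals $1$ at $j$ and $0$ at the other points of this set. With
$h=1$ and $G=0$, the sum (\ref{final}) is the integer $N_j$. Compute it
within $1/4$ and round.
\end{proof}

\begin{corollary}\label{sample}
A randomized polynomial time algorithm draws a point of $\p\cap\Z^d$
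whose law is within $2^{-n}$, in total variation, of the law
proportional to $e^{-F(x)}$.
\end{corollary}

\begin{proof}
Enclose $\p$ in a box. Polynomially many bisections along the coordinate
axes reduce it to a single integral point. At each bisection, choose a
half with probability proportional to the sum of $e^{-F}$ over the
points of $\p\cap\Z^d$ in that half. For $h=1$ and $G=0$, the normalized
sum of Theorem \ref{main} is at least $1$, so these sums are known with
exponentially small \emph{relative} error. Hence each probability is
known with exponentially small error, and the errors add up.
\end{proof}

\section{Examples in low dimension}

We first give two families of sums covered by Theorem \ref{phase}.

\begin{example}{\rm
Let $\alpha\in\Q$ and $\beta=u/v$, with $v>0$. The sum
$$
\sum_{x=0}^Ne^{2i\pi\alpha x\lfloor\beta x\rfloor}
$$
is the sum of $e^{2i\pi\alpha xy}$ over the integral points of the
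polygon $0\leq x\leq N$, $0\leq ux-vy\leq v-1$. It can be computed in
time polynomial in $\log N$, in $n$ and in the size of $\alpha$ and
$\beta$.}
\end{example}

\begin{example}{\rm
Let $\zeta=e^{2i\pi/q}$, and let $a,r,p$ be integers with $p$ prime to
$q$. For a $q$-th root of unity $\omega\neq1$, we have
$\sum_{y=0}^{q-1}y\omega^y=q/(\omega-1)$. Hence
$$
\frac1q\sum_{k=1}^{q-1}\frac{\zeta^{ak^2+rk}}{(1-\zeta^k)(1-\zeta^{kp})}
=\frac1{q^3}\sum_{k=1}^{q-1}\ \sum_{y,z=0}^{q-1}
yz\,\zeta^{ak^2+k(r+y+pz)}.
$$
For $a=0$, the left hand side is the Fourier-Dedekind sum which occurs
in the vertex terms of \cite{bv}. The identity shows that its quadratic
twists can also be approximated in polynomial time. The same argument
applies to any fixed number of factors in the denominator.}
\end{example}

We turn to the limits of the method. In degree $4$, Theorem \ref{cover}
is false.

\begin{example}{\rm
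On $[0,N]\times[0,N^2]$, the polynomial $F=(y-x^2)^2$ attains its
minimum at $N+1$ integral points. A convex set on which $F$ vanishes is
a single point. So, for $T=0$, at least $N+1$ polytopes are needed.}
\end{example}

No other method is likely to do better. We use the theorem of Manders
and Adleman \cite{ma}: given positive integers $a,b,c$, it is
NP-complete to decide whether
\begin{equation}\label{congruence}
x^2\equiv a\pmod b,\qquad0<x<c,
\end{equation}
has a solution. Part (a) below is essentially the reduction used in
\cite{dhkw}.

\begin{proposition}\label{hard}
Let $d\geq2$ and $h=1$.

(a) For $\deg F=4$ and $G=0$, it is NP-hard to compute (\ref{sum})
within a factor $2$.

(b) For $F=0$ and $\deg G=3$, it is NP-hard to compute (\ref{sum})
within $1/4$.
\end{proposition}

\begin{proof}
It is enough to take $d=2$. For (a), let $\p$ be the rectangle
$1\leq x\leq c-1$, $|y|\leq a+c^2$, let $N$ be its number of integral
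points, and let $F=2N(x^2-a-by)^2$. If (\ref{congruence}) has a
solution, the sum is at least $1$. Otherwise it is at most
$Ne^{-2N}<1/4$.

For (b), observe that
$$
\sum_{x=1}^{c-1}\ \sum_{y=0}^{b-1}e^{2i\pi y(x^2-a)/b}
$$
is $b$ times the number of solutions of (\ref{congruence}).
\end{proof}

Thus, if ${\rm P}\neq{\rm NP}$, condition (\ref{degrees}) describes
exactly the tractable degrees in every dimension $d\geq2$. Our results
leave open the case $d=1$ with a phase of degree at least $3$.

\end{document}
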